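\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\vc}{{\mathbf c}}
\newcommand{\vq}{{\mathbf q}}
\newcommand{\vv}{{\mathbf v}}
\newcommand{\vC}{{\mathbf C}}
\newcommand{\vH}{{\mathbf H}}
\newcommand{\vT}{{\mathbf T}}
\newcommand{\vU}{{\mathbf U}}
\newcommand{\vW}{{\mathbf W}}
\newcommand{\vX}{{\mathbf X}}
\newcommand{\vZ}{{\mathbf Z}}
\newcommand{\tvc}{\tilde{\mathbf c}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Curve Shortening for proper curves in $\R^n$]{The Initial Value
  Problem for Noncompact Curve Shortening in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
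  We show that Curve Shortening is well posed for all proper curves in
  $\R^n$.  The curves may be immersed, and nothing is assumed about the
  growth of their curvature or length.  A smooth complete solution is
  determined by its initial curve whenever that curve is proper.  Without
  properness this is false, even for embedded plane curves.  Every proper,
  locally rectifiable curve has a canonical weak evolution for all time,
  which depends continuously on the curve and is the limit of all smooth
  approximations.

  The positive results follow from one estimate, which bounds the influence
  of the distant parts of a curve in terms of their distance alone.  We use
  it to classify the rotating expanding solitons.  Any two distinct
  generalized logarithmic spirals are the ends of exactly one such soliton,
  and this soliton attracts the curves with the same asymptotics.
\end{abstract}

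\section{Introduction}
\label{sec:introduction}

A moving immersed curve $\vc(p,t)$ in $\R^n$ is a solution of \emph{Curve
Shortening} if
\begin{equation}
  \vc_t^\perp=\vc_{ss}.
  \label{eq:CS}
\end{equation}
Here $s$ denotes arc length and $\perp$ the component normal to the curve.
A closed curve determines its own evolution.  For a noncompact curve this is
far from clear, since \eqref{eq:CS} is a heat equation, and the heat equation
on a line has nonzero solutions with zero initial data.

Altschuler, Altschuler, Angenent and Wu \cite{AAAW} catalogued the solutions
of \eqref{eq:CS} that have a one-parameter group of symmetries.  Most of them
are noncompact, and they show how complicated the end of a space curve can be.
Their catalogue raises three questions about general solutions.  Does a
noncompact curve determine its evolution?  Can the evolution be continued
through singularities in a canonical way?  Do solitons describe what happens
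for large times?

The known uniqueness theorems are of two kinds.  Those of Chen and Yin
\cite{ChenYin} and of Lee and Ma \cite{LeeMa} hold in any codimension, but
they restrict the curvature at infinity.  Those of Chou and Zhu \cite{ChouZhu}
and of Daskalopoulos and Saez \cite{DS} have no such restriction, but they
concern plane curves whose ends are graphs.  Uniqueness for all properly
embedded plane curves is a conjecture recorded by Peachey \cite{Peachey}.  For
space curves there is no comparison principle, and we know of no uniqueness
theorem that is free of curvature hypotheses.

The method of continuing a closed curve through its singularities by lifting it
to a higher dimension is due to Altschuler and Grayson \cite{AG}; see also
\cite{Deckelnick,Sun}.  Convergence to expanding solitons was proved for entire
graphs in codimension one by Ecker and Huisken \cite{EH89}.  The long time
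behaviour of noncompact space curves has recently been studied under a
smallness condition \cite{MiuraRupp} and for curves with convex projections
\cite{Mramor}.

By a \emph{proper curve} we mean a locally Lipschitz map $\vc:\R\to\R^n$ with
$|\vc(p)|\to\infty$ as $|p|\to\infty$.  We assume $n\ge2$, and we consider
three kinds of solution.

\begin{description}
\item[Proper solutions] These are smooth proper maps
  $\vc:\R\times[0,T]\to\R^n$ for which each $\vc(\cdot,t)$ is an immersion and
  \eqref{eq:CS} holds.  In \cite{Peachey} such maps are called uniformly
  proper.
\item[Complete solutions] These are smooth families of immersions
  $\vc:\R\times[0,T]\to\R^n$ with $\vc_t=\vc_{ss}$, for which both ends have
  infinite length at all times.
\item[Weak solutions] These are limits of proper solutions in
  $\R^N\supset\R^n$.  The limit is taken in the sense of currents: the
  integrals of all smooth compactly supported one-forms converge.
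\end{description}

\subsection*{Summary of main results}
Our basic result is the locality estimate in Theorem~\ref{thm:locality}.
Suppose that two proper solutions start from curves which can be deformed into
each other inside the ball $B_R$ by sweeping out an area $d$.  Then at time
$T$ their distance in $B_r$, measured by integrals of one-forms, is at most
\[
d+48\pi\,\frac{T(r^2+T)}{R^2}.
\]
The estimate contains no information about the curves outside $B_R$, and it
does not depend on $n$.

Letting $R\to\infty$ we find that \emph{a proper curve in $\R^n$ is the initial
curve of at most one proper or complete solution}
(Theorem~\ref{thm:uniqueness}).  For solutions that are smooth up to $t=0$ this
contains the conjecture in \cite{Peachey}, and it extends that statement to
immersed curves in every codimension.  One might expect completeness alone to
suffice, as it does for Ricci flow on surfaces \cite{Topping}.  It does not.
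In Theorem~\ref{thm:nonuniqueness} we construct a smooth embedded plane curve
from which two different complete solutions emerge.

In \S\ref{sec:weak} we show that \emph{every proper curve has exactly one weak
solution, which exists for all time and depends continuously on the curve}
(Theorem~\ref{thm:weak}).  The area between two solutions does not increase,
so every proper soliton in \cite{AAAW} is stable in the sense of area.

In \S\ref{sec:expanders} we turn to the rotating expanding solitons.  Their
ends were shown in \cite{AAAW} to be asymptotic to generalized logarithmic
spirals.  We prove that \emph{every ordered pair of distinct spirals belongs to
exactly one soliton, and every Lipschitz curve with these asymptotics converges
to that soliton after rescaling} (Theorems~\ref{thm:classification} and
\ref{thm:attraction}).  We do not study the size of the singular set of a weak
solution, and our uniqueness theorem does not apply to the solitons in
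\cite{AAAW} that are not proper.

To prove the locality estimate we cut a solution far from the origin and
attach new ends to it.  This produces two corners.  However wild the solution
is, a corner turns by less than $\pi$, so the new curve fails to satisfy
\eqref{eq:CS} by an area of at most $2\pi$ per unit time.  This area spreads
along the curve by a linear heat equation, and little of it reaches $B_r$.

Several ingredients have predecessors.  Ramps come from \cite{AG}.  Perelman
\cite{Perelman} controlled closed curves in higher codimension by combining
ramps with the area of spanning surfaces.  For plane graphs, the relation
between accumulated area and the heat equation was used by Sobnack and Topping
\cite{SobnackTopping}.  Lemma~\ref{lem:duhamel} is a localized version of the
usual Duhamel argument for contraction semigroups.

\section{Ramps and the area they sweep out}
\label{sec:ramps}

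A \emph{ramp} is a graph $\vX(x)=(x,\vU(x))$ in $\R^{1+n}$, where $x\in\R$ and
$\vU$ is smooth and periodic.  A family of ramps solves \eqref{eq:CS} when
\begin{equation}
  \vX_t=a\vX_{xx},\qquad a=\frac1{|\vX_x|^2}=\frac1{1+|\vU_x|^2}.
  \label{eq:ramp}
\end{equation}
Each component of $\vU_x$ then satisfies $v_t=(av_x)_x$.  It is bounded by the
maximum principle and H\"older continuous by Nash's theorem.  Schauder theory
now shows that solutions of \eqref{eq:ramp} exist for all time and depend
smoothly on their initial data.  They are proper solutions in $\R^{1+n}$.  We
write $\cL=\partial_t-a\partial_x^2$ and note that, for any point $\vX_0$,
\begin{equation}
  \cL\bigl(|\vX-\vX_0|^2+2t\bigr)=0.
  \label{eq:sphere}
\end{equation}

An infinitesimal variation $\vW$ of a solution is a periodic solution of
\begin{equation}
  \vW_t=a\vW_{xx}-2a^2\langle\vX_x,\vW_x\rangle\vX_{xx}.
  \label{eq:linearized}
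\end{equation}
The area it sweeps out is $|\Xi|\,dx$, where $\Xi=\vX_x\wedge\vW$.  Although
\eqref{eq:linearized} is a system, this area is dominated by a scalar equation.

\begin{lemma}
  \label{lem:kato}
  Let $m$ be a periodic solution of $m_t=(am_x)_x$.  If $|\Xi|\le m$ at time
  $\tau$, then $|\Xi|\le m$ at all later times.
\end{lemma}
\begin{proof}
  Write $\vX_{xx}=\alpha\vX_x+\vX_{xx}^\perp$ and
  $\vW_x=\beta\vX_x+\vW_x^\perp$.  Then $a_x=-2a\alpha$, and the last term in
  \eqref{eq:linearized} is $-2a\beta\vX_{xx}$.  We find
  \begin{align*}
    \Xi_t-(a\Xi_x)_x
    &=-2a\beta\,\vX_x\wedge\vX_{xx}-2a\,\vX_{xx}\wedge\vW_x
      +2a\alpha\,\vX_x\wedge\vW_x\\
    &=-2a\,\vX_{xx}^\perp\wedge\vW_x^\perp .
  \end{align*}
  The right hand side is orthogonal to $\Xi$.  For $\eta>0$ the function
  $h=(|\Xi|^2+\eta^2)^{1/2}$ therefore satisfies
  \[
  h_t-(ah_x)_x=-\frac ah\bigl(|\Xi_x|^2-h_x^2\bigr)\le0 .
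  \]
  Apply the maximum principle and let $\eta\to0$.
\end{proof}

The primitive of $m$ satisfies $\cL F=0$, so it can be compared with the
function in \eqref{eq:sphere}.  This is what keeps distant area away from the
origin.

\begin{lemma}
  \label{lem:localize}
  Let $\vX$ and $\vW$ have period $3R$, and let $I\subset(-R,R)$ be an
  interval containing $0$.  Assume that $|\vX(x,\tau)|^2\ge R^2/2$ for all
  $x\notin I$.  Let $M_{\rm in}$ and $M_{\rm out}$ be the integrals of
  $|\Xi(\cdot,\tau)|$ over $I$ and over the rest of one period.  Then for
  $\rho\le R$ and $t\ge\tau$,
  \[
  \int_{\{|\vX(x,t)|\le\rho\}}|\Xi(x,t)|\,dx
  \le M_{\rm in}+6M_{\rm out}\,\frac{\rho^2+2(t-\tau)}{R^2}.
  \]
\end{lemma}
\begin{proof}
  Split $|\Xi(\cdot,\tau)|$ into the two corresponding periodic functions, and
  evolve them by $m_t=(am_x)_x$.  Lemma~\ref{lem:kato} gives
  $|\Xi|\le m_{\rm in}+m_{\rm out}$.  The integral of $m_{\rm in}$ over a
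  period is constant, and the set $\{|\vX|\le\rho\}$ lies within one period.
  This accounts for the first term.

  Let $F$ solve $\cL F=0$ with $F(x,\tau)=\int_0^xm_{\rm out}\,dx$, so that
  $F_x=m_{\rm out}$ at all times.  At time $\tau$ we have $F=0$ on $I$, and
  for $x\notin I$
  \[
  |F|\le M_{\rm out}\Bigl(1+\frac{|x|}{3R}\Bigr)
  \le \frac{3M_{\rm out}}{R^2}|\vX|^2 .
  \]
  Since $F$ grows linearly in $x$ and $|\vX|^2$ quadratically,
  \eqref{eq:sphere} and the maximum principle give
  \[
  |F|\le \frac{3M_{\rm out}}{R^2}\bigl(|\vX|^2+2(t-\tau)\bigr)
  \qquad(t\ge\tau).
  \]
  Evaluate this at the first and last points of $\{|\vX|\le\rho\}$ and
  subtract.
\end{proof}

Now let $\vZ(x,t)$, $t_0\le t\le T$, be any family of ramps of period $3R$
that is absolutely continuous in $t$ with values in $C^k$ for every $k$.  Its
\emph{defect} is
\[
e\,dx=\bigl|\vZ_x\wedge(\vZ_t-a\vZ_{xx})\bigr|\,dx
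=|\vZ_t^\perp-\vZ_{ss}|\,ds,\qquad a=|\vZ_x|^{-2}.
\]

\begin{lemma}
  \label{lem:duhamel}
  Suppose that for each $\tau$ the ramp $\vZ(\cdot,\tau)$ satisfies the
  hypothesis of Lemma~\ref{lem:localize} with an interval $I_\tau$.  Let
  $E_{\rm in}$ and $E_{\rm out}$ be the space-time integrals of $e$ over the
  intervals $I_\tau$ and over the rest of one period.  Let $\vX$ solve
  \eqref{eq:ramp} with $\vX(t_0)=\vZ(t_0)$.  Then every one-form $\omega$
  supported in $B_\rho$, $\rho\le R$, satisfies
  \[
  \Bigl|\int_{\vZ(T)}\omega-\int_{\vX(T)}\omega\Bigr|
  \le\sup|d\omega|\,
  \Bigl(E_{\rm in}+6E_{\rm out}\,\frac{\rho^2+2(T-t_0)}{R^2}\Bigr).
  \]
\end{lemma}
\begin{proof}
  Let $\vX^\tau(t)$, $t\ge\tau$, solve \eqref{eq:ramp} with
  $\vX^\tau(\tau)=\vZ(\tau)$.  The curves $\vX^\tau(T)$ join $\vX(T)$ to
  $\vZ(T)$.  For almost every $\tau$ the derivative $\vW=\partial_\tau\vX^\tau$
  solves \eqref{eq:linearized} and equals $\vZ_t-a\vZ_{xx}$ at time $\tau$.  In
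  particular $|\Xi|=e$ at that time.  Moreover
  \[
  \frac d{d\tau}\int_{\vX^\tau(T)}\omega=\int d\omega(\vW,\vX^\tau_x)\,dx .
  \]
  Estimate this by Lemma~\ref{lem:localize} and integrate over $\tau$.
\end{proof}

\section{Attaching ends to a moving arc}
\label{sec:ends}

Let $\vc:[-1,1]\times[t_0,T]\to\R^n$ be continuous, and smooth on each of
finitely many closed time intervals that cover $[t_0,T]$.  It need not be an
immersion or satisfy any equation.  We assume that
\begin{equation}
  |\vc(\pm1,t)|>R\ \text{ for all }t,\qquad R^2>4(T-t_0).
  \label{eq:far-endpoints}
\end{equation}
In this section we complete this arc to a ramp whose defect is under control.

For $0<\eps<R/2$ put
\[
b(t)=\eps\Bigl(2-\frac{t-t_0}{T-t_0}\Bigr),
\]
and define $\vU$ for $|x|\le b(t)$ by $\vU(b(t)p,t)=\vc(p,t)$.  We call this
part of the graph the \emph{inner arc}.  To extend $\vU$ with period $3R$ we
solve \eqref{eq:ramp} in
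\[
Q=\{(x,t): b(t)<x<3R-b(t),\ t_0<t\le T\}.
\]
The values on the left and right sides of $Q$ are $\vc(1,t)$ and $\vc(-1,t)$.
At time $t_0$ we let $\vU=\vc(1,t_0)$ for $x\le R$ and $\vU=\vc(-1,t_0)$ for
$x\ge2R$, and we interpolate linearly in between.  Because $b$ decreases, this
problem is solvable no matter how fast the endpoints move.

\begin{lemma}
  \label{lem:outer}
  This boundary value problem has a solution that is continuous on $\bar Q$
  and smooth in $Q$, with $\vU_x$ bounded and $\vU_t,\vU_{xx}\in L^2(Q)$.  The
  resulting periodic graph $\vZ=(x,\vU)$ satisfies
  \begin{equation}
    |\vZ(x,t)|^2\ge R^2-2(T-t_0)>R^2/2\qquad\text{for }|x|\ge b(t).
    \label{eq:outer-far}
  \end{equation}
\end{lemma}
\begin{proof}
  The parabolic boundary of $Q$ projects one-to-one onto an interval of the
  $x$-axis.  The boundary values therefore form a function $G(x)$.  It is
  Lipschitz, with constant $K$, say.  Replace $a$ by a smooth function of
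  $\vU_x$ that takes values in a compact subinterval of $(0,1]$ and agrees
  with $a$ for $|\vU_x|\le K$.

  For any measurable coefficient $\tilde a(x,t)$ with values in this
  subinterval, the linear problem $\vU_t=\tilde a\vU_{xx}$ has a unique
  solution with $\vU_t,\vU_{xx}\in L^2$, and the bounds do not depend on
  $\tilde a$.  Indeed, map $Q$ to a rectangle, subtract the linear interpolant
  of the lateral values, and multiply the equation by the second spatial
  derivative.  This gives the a priori estimate, and the method of continuity
  gives existence.  Schauder's fixed point theorem in $L^2(H^1)$ now provides a
  solution of the modified nonlinear problem.  It is continuous on $\bar Q$,
  and it is smooth in $Q$ by the interior estimates used for \eqref{eq:ramp}.

  Let $u$ and $g$ be the components of $\vU$ and $G$ along a unit vector.  If
  $(x_1,t_1)$ lies on a side of $Q$, then $|x-x_1|$ is a linear function on
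  $Q\cap\{t\le t_1\}$.  Comparison with $g(x_1)\pm K|x-x_1|$ gives
  $|u(x,t_1)-g(x_1)|\le K|x-x_1|$.  Hence
  \[
  u(x,t)-u(y,t)-K|x-y|\le0
  \]
  if $x=y$ or if one of the two points lies on the parabolic boundary.  For
  $x\ne y$ the left hand side is annihilated by
  $\partial_t-\tilde a(x,t)\partial_x^2-\tilde a(y,t)\partial_y^2$, so the
  inequality holds everywhere.  Thus $|\vU_x|\le K$, and $\vU$ solves the
  original equation.

  The function $|\vZ|^2+2(t-t_0)$ is at least $R^2$ on the parabolic boundary
  of $Q$ and on that of its translate by $-3R$.  By \eqref{eq:sphere} the same
  is true inside both regions.  All other points with $|x|\ge b(t)$ have
  $|x|\ge R$.  This proves \eqref{eq:outer-far}.
\end{proof}

The curve $\vZ$ has corners at $x=\pm b(t)$.  We round them by convolving in
$x$ with an even mollifier $\phi_\delta\ge0$ supported in $(-\delta,\delta)$.
For small $\delta$ the result $\vZ^\delta$ satisfies the hypotheses of
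Lemma~\ref{lem:duhamel} with $I_\tau=(-b(\tau)+\delta,b(\tau)-\delta)$.

\begin{lemma}
  \label{lem:corner}
  Let $E$ be the space-time integral of the defect of the inner arc.  Then the
  defects of $\vZ^\delta$ satisfy
  \[
  \limsup_{\delta\to0}E_{\rm in}\le E,\qquad
  \limsup_{\delta\to0}E_{\rm out}\le2\pi(T-t_0).
  \]
\end{lemma}
\begin{proof}
  We have $\vZ_t\in L^2$, while $\vZ_{xx}$ is the sum of an $L^2$ function and
  point masses at the corners.  Outside the $\delta$-neighborhoods of the
  corners, $\vZ^\delta_t$ and $\vZ^\delta_{xx}$ converge in $L^2$, and
  $\vZ^\delta_x$ converges boundedly almost everywhere.  There the defect
  converges in $L^1$ to that of $\vZ$, which vanishes in $Q$.

  The neighborhoods of the corners have area $\cO(\delta)$.  In them
  $\vZ^\delta_t$ and the $L^2$ part of $\vZ_{xx}$ contribute
  $\cO(\sqrt\delta)$.  It remains to consider the point masses.  For almost
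  every $t$ the derivative $\vZ_x$ has one-sided limits $\vv_\pm$ at $x=b(t)$.
  Put $\vq=\vv_+-\vv_-$ and $\theta(x)=\int_{-\infty}^{x-b}\phi_\delta$.  Then
  $\vZ^\delta_x=\vv_-+\theta\vq+o(1)$ uniformly for $|x-b|\le\delta$, so that
  \[
  \int\frac{|\vZ^\delta_x\wedge\vq|}{|\vZ^\delta_x|^2}\,\phi_\delta(x-b)\,dx
  \longrightarrow
  \int_0^1\frac{|\vv_-\wedge\vq|}{|\vv_-+\theta\vq|^2}\,d\theta .
  \]
  The convergence is bounded.  The limit is the angle between $\vv_-$ and
  $\vv_+$, which is less than $\pi$.  The other corner is treated in the same
  way.
\end{proof}

\section{The locality estimate}
\label{sec:locality}

\subsection{The area between two proper curves}
An \emph{$R$-arc} of a proper curve $\vc$ is its restriction to an interval
$[p_-,p_+]$ such that $|\vc(p)|>R$ for $p\le p_-$ and for $p\ge p_+$.  We
parametrize it affinely by $[-1,1]$.  An \emph{$R$-homotopy} from $\vc$ to
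$\tvc$ is a Lipschitz map $\vH:[-1,1]\times[0,1]\to\R^n$ that joins an $R$-arc
of $\vc$ to an $R$-arc of $\tvc$ and satisfies $|\vH(\pm1,\lambda)|>R$.  We set
\[
d_R(\vc,\tvc)=\inf_{\vH}\iint|\vH_p\wedge\vH_\lambda|\,dp\,d\lambda .
\]
Sliding an $R$-arc along the curve to another $R$-arc sweeps out no area, and
neither does an increasing Lipschitz reparametrization.  Hence $d_R$ satisfies
the triangle inequality, and we may use arcs as long as we like.  If the two
curves are smooth, we may take $\vH$ smooth on each of finitely many
$\lambda$-intervals.  To see this, mollify $\vH$ and restore its boundary arcs
by linear homotopies.

We say that $\vc^i$ \emph{converges} to $\vc$ if $d_R(\vc^i,\vc)\to0$ for every
$R$.  By Stokes' theorem this implies convergence as currents.  Linear
homotopies show that $\vc^i$ converges to $\vc$ if
\begin{equation}
  \parbox{0.82\textwidth}{$\vc^i\to\vc$ locally uniformly, with locally
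  uniform Lipschitz bounds, and $|\vc^i(p)|\to\infty$ as $|p|\to\infty$,
  uniformly in $i$.}
  \label{eq:criterion}
\end{equation}

\subsection{The estimate}
For a smooth one-form with compact support in $B_r$ we write
$\|\omega\|_r=\sup|d\omega|+2r^{-1}\sup|\omega|$.

\begin{theorem}
  \label{thm:locality}
  Let $\vc$ and $\tvc$ be proper solutions in $\R^n$ on $[0,T]$, and let
  $R^2\ge4(r^2+T)$.  Then every one-form $\omega$ with compact support in
  $B_r$ satisfies
  \[
  \Bigl|\int_{\vc(T)}\omega-\int_{\tvc(T)}\omega\Bigr|
  \le\|\omega\|_r\Bigl(d_R\bigl(\vc(0),\tvc(0)\bigr)
  +48\pi\,\frac{T(r^2+T)}{R^2}\Bigr).
  \]
\end{theorem}
\begin{proof}
  Choose $j$ so large that both solutions lie outside $\bar B_R$ for $|p|\ge j$
  and $0\le t\le T$.  Rescale $p$ so that $j=1$.  Let $\vH$ be a piecewise
  smooth $R$-homotopy between the restrictions of $\vc(0)$ and $\tvc(0)$ to
  $[-1,1]$, and let $A$ be its area.

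  For $0<\eta<r^2$ we define two moving arcs on $[-1,1]\times[-\eta,T]$.  The
  first is at rest until $t=0$ and then follows $\vc$.  The second runs through
  the homotopy $\vH$ while $-\eta\le t\le0$ and then follows $\tvc$.  Both
  satisfy \eqref{eq:far-endpoints} with $t_0=-\eta$, and they coincide at time
  $t_0$.  Attach ends to them as in \S\ref{sec:ends}, using the same $\eps$ and
  $\delta$.  The two resulting families of ramps have the same initial curve.
  Lemma~\ref{lem:duhamel} therefore compares both with the same solution $\vX$.

  Choose a smooth function $\chi$ supported in $(-r,r)$ with $0\le\chi\le1$,
  $\chi(0)=1$ and $|\chi'|\le2/r$.  The form $\hat\omega=\chi(x)\omega$ on
  $\R^{1+n}$ is supported in $B_\rho$ with $\rho^2=2r^2$, and
  $|d\hat\omega|\le\|\omega\|_r$.  By \eqref{eq:outer-far} only the inner arcs
  meet this ball.  Apply Lemma~\ref{lem:duhamel} to both families, let
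  $\delta\to0$, and use Lemma~\ref{lem:corner}.  We find that the integrals of
  $\hat\omega$ over the arcs $(\eps p,\vc(p,T))$ and $(\eps p,\tvc(p,T))$,
  $|p|\le1$, differ by at most
  \begin{equation}
    \|\omega\|_r\Bigl(E+\tilde E
    +48\pi\,\frac{(T+\eta)(r^2+T+\eta)}{R^2}\Bigr).
    \label{eq:before-limit}
  \end{equation}
  Here $E$ and $\tilde E$ are the total defects of the two inner arcs.

  For $0\le t\le T$ the inner arcs $(b(t)p,\vc(p,t))$ and $(b(t)p,\tvc(p,t))$
  converge smoothly to immersed solutions of \eqref{eq:CS} as $\eps\to0$,
  uniformly in $\eta$.  Their defects on this time interval therefore tend to
  zero.  For $-\eta\le t\le0$ we bound the defect by the sum of
  $|\vZ_t^\perp|\,ds$ and $|\vZ_{ss}|\,ds$.  The integral of the first term is
  the area swept out.  It is $\cO(\eps)$ for the first arc and $A+\cO(\eps)$
  for the second, uniformly in $\eta$.  The integral of the second term is
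  $\cO(\eta)$ for fixed $\eps$.  Letting first $\eta\to0$ and then $\eps\to0$
  in \eqref{eq:before-limit}, we obtain the theorem with $A$ in place of $d_R$.
  Finally take the infimum over $\vH$.
\end{proof}

\section{Uniqueness and non-uniqueness}
\label{sec:uniqueness}

\subsection{Proper initial curves}
Theorem~\ref{thm:locality} compares currents, in which different strands of a
curve might cancel.  For analytic curves this does not happen.

\begin{lemma}
  \label{lem:analytic}
  A proper real analytic immersed curve passes only once through each of its
  points, apart from a discrete set.  If two such curves define the same
  current, then they differ by an orientation preserving reparametrization.
\end{lemma}
\begin{proof}
  Parametrize both curves by arc length.  Suppose that the pairs $(s,s')$ with
  $\vc(s)=\tvc(s')$ have an accumulation point.  Near it both curves are
  analytic graphs over the same line, and these graphs agree on a set with an
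  accumulation point.  By analytic continuation $\tvc(s)=\vc(s_0\pm s)$ for all
  $s$.

  Apply this to $\tvc=\vc$ and to pairs with $s\ne s'$.  Such pairs cannot
  accumulate on the diagonal, since $\vc$ is an immersion.  The identity
  $\vc(s)=\vc(s_0+s)$ with $s_0\ne0$ contradicts properness, and
  $\vc(s)=\vc(s_0-s)$ would give $\vc_s(s_0/2)=0$.  This proves the first
  claim.

  If $\tvc$ is not a reparametrization of $\vc$, then the two curves meet in a
  discrete set, and a form supported near a simple point of $\vc$ off $\tvc$
  distinguishes them.  Reversing the orientation changes the sign of a nonzero
  current.
\end{proof}

\begin{lemma}
  \label{lem:complete}
  A complete solution whose initial curve is proper is a proper solution.
\end{lemma}
\begin{proof}
  Given $R$, choose $p_0$ with $|\vc(p,0)|\ge R$ for $p\ge p_0$.  The function
  $g=R^2-|\vc|^2-2t$ satisfies $g_t=g_{ss}$ and $g\le R^2$.  At $t=0$ it is
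  nonpositive for $p\ge p_0$.

  Let $\ell(p,q,t)$ be the length between the parameter values $p$ and $q$.
  Since $\vc_t=\vc_{ss}$ we have $\ell_t\le0$.  As a function of either
  endpoint, $\ell$ therefore satisfies
  \[
  (\partial_t-\partial_s^2)e^{t-\ell}=-\ell_te^{t-\ell}\ge0 .
  \]
  The maximum principle on $[p_0,q]$ gives
  \[
  g(p,t)\le R^2\bigl(e^{t-\ell(p_0,p,t)}+e^{t-\ell(p,q,t)}\bigr).
  \]
  Let $q\to\infty$.  By completeness
  $g(p,t)\le R^2e^{T-\ell(p_0,p,T)}$, which tends to zero as $p\to\infty$.
  Hence $|\vc|^2\ge R^2/2-2T$ for all large $p$ and all $t\in[0,T]$.  The other
  end is treated in the same way, and $R$ is arbitrary.
\end{proof}

\begin{theorem}
  \label{thm:uniqueness}
  Let $\vc$ and $\tvc$ be solutions in $\R^n$ on $[0,T]$, each of which is
  proper or complete.  If they have the same proper initial curve, then at each
  time they differ only by a reparametrization.
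\end{theorem}
\begin{proof}
  By Lemma~\ref{lem:complete} both solutions are proper.  We have
  $d_R(\vc(0),\tvc(0))=0$ for all $R$.  Apply Theorem~\ref{thm:locality} on
  $[0,t]$ and let $R\to\infty$.  This shows that $\vc(t)$ and $\tvc(t)$ define
  the same current.  For $t>0$ both curves are real analytic, because they are
  locally graphs of solutions of the analytic parabolic system \eqref{eq:ramp}
  \cite{Friedman}.  Now use Lemma~\ref{lem:analytic}.
\end{proof}

In particular, every symmetry of a proper initial curve is inherited by the
solution.  Entire graphs over a line, in any codimension, have at most one
smooth graphical evolution.

\subsection{A complete curve with two evolutions}
Our example zigzags from left to right with growing amplitude and accumulates
on the $x$-axis.  Its turning points annihilate each other in pairs.  The
pairing can be done in two ways, and the end of the curve goes off to the right
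or to the left accordingly.

\begin{theorem}
  \label{thm:nonuniqueness}
  There is a smooth embedded curve in $\R^2$ that is the initial curve of two
  complete embedded solutions on some interval $[0,T]$.  The two solutions
  have different images at every time $t>0$.
\end{theorem}
\begin{proof}
  We use graphs $x=w(y,t)$ over $y>0$, for which \eqref{eq:CS} reads
  $w_t=(\arctan w_y)_y$.  Choose $1=y_1>y_2>\cdots>0$ with
  \[
  y_{m+1}\le\frac{y_m}4,\qquad\sum_{i>m}40\,i\,y_i<\frac{y_m^2}{100}
  \qquad(m\ge1).
  \]
  Let $w_0$ be smooth, equal to $0$ for $y\ge2$, equal to $(-1)^m10m$ on
  $[2y_{m+1},y_m]$, and monotone on $[y_m,2y_m]$.  On the part of $[y_m,2y_m]$
  where $10m-5\le(-1)^mw_0\le10m-2$ we take $w_0$ linear.

  For $l\ge1$ replace $w_0$ by the constant $(-1)^l10l$ on $[0,y_l]$.  Extend
  this function to $\R$ by odd reflection about its value at $y=0$, and let
  $w^l$ be the bounded solution with these data.  Then $w^l(0,t)=(-1)^l10l$.
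  Comparison with shrinking circles gives $|w^l|<2$ for $y\ge4$ and $t<2$.

  Let $m\le l$ both be even, and put $z_m=3y_m/4$.  A shrinking circle of
  initial radius $y_m/4$ shows that $w^l(z_m,t)>10m-1$ for $t\le y_m^2/64$.  We
  claim that
  \begin{equation}
    w^l(\cdot,t_*)>10m-2\ \text{ on }[0,z_m]
    \quad\text{for some }t_*\le y_m^2/64 .
    \label{eq:merge}
  \end{equation}
  Let $\varphi$ be the $C^1$ convex function that vanishes for $w\ge10m-1$, has
  $\varphi''=1$ on $(10m-2,10m-1)$, and is linear for $w\le10m-2$.  Put
  $N(t)=\int_0^{z_m}\varphi(w^l)\,dy$.  Our choice of the $y_i$ gives
  $N(0)<y_m^2/100$.  For $t\le y_m^2/64$ there are no boundary terms in
  \[
  N'(t)=-\int_0^{z_m}\varphi''(w^l)\,w^l_y\arctan w^l_y\,dy .
  \]
  As long as the inequality in \eqref{eq:merge} fails, $w^l$ crosses the range
  $[10m-2,10m-1]$ on an interval of length at most $1$.  Since $v\arctan v$ is
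  convex, Jensen's inequality then gives $N'\le-\pi/4$.  Because $N\ge0$, this
  proves \eqref{eq:merge}.

  Fix $x\in(10m-5,10m-2)$.  Initially $w^l-x$ has exactly one zero in
  $[z_m,4]$.  We use Sturm's theorem \cite{Angenent}: if the boundary values do
  not vanish, then the number of zeros does not increase, and it drops whenever
  a multiple zero occurs.  Apply this on $[z_m,4]$ until time $t_*$, and on
  $[0,4]$ afterwards.  The boundary values have opposite signs, so there is
  always exactly one zero, and it is simple.  Call it $y=h^l_m(x,t)$.

  The graph of $h^l_m$ solves \eqref{eq:CS} for $t\le1$.  We have $0<h^l_m<4$,
  and the initial function is linear with slope at most $1$ in absolute value.
  The interior estimates of \cite{EH91} bound its derivatives for
  $|x-(10m-\frac72)|\le1$, independently of $l$ and $m$.  Choose $T\le1$ so
  that the resulting curvature bound is less than $1/T$.

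  Now let $l\to\infty$ through a subsequence of even numbers.  Grim Reapers
  bound the $w^l$ locally in $y>0$, and \cite{EH91} bounds their derivatives.
  We obtain a smooth solution $w^+$ on $(0,\infty)\times[0,T]$ with initial
  value $w_0$.  For each even $m$ the $h^l_m$ converge to a solution $h_m$,
  which is positive by the strong maximum principle.  Its graph is part of the
  graph of $w^+$.  For $t\ge y_m^2/64$ we have $w^+(y,t)\ge x$ whenever
  $y<h_m(x,t)$.  Hence
  \[
  \lim_{y\to0}w^+(y,t)=+\infty\qquad(0<t\le T).
  \]

  It remains to parametrize this solution so that $\vc_t=\vc_{ss}$.  The normal
  trajectory that starts on the graph of $h_m$ at $x=10m-\frac72$ moves a
  distance less than $1$, so it stays on that graph until time $T$.
  Trajectories do not cross, and every initial point lies above one of these
  special points.  Hence no trajectory reaches $y=0$.  None escapes to
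  $y=\infty$, since the curvature is bounded for large $y$.  Thus the normal
  parametrization is defined on all of $[0,T]$.  It is complete, because one
  end goes to $y=\infty$ and the other passes through points with $x>10m-5$ for
  every even $m$.

  Odd values of $l$ and $m$ give a complete solution $w^-$ in the same way.  It
  has the same initial curve, and $w^-(y,t)\to-\infty$ as $y\to0$ for every
  $t>0$.
\end{proof}

\section{Flow through singularities}
\label{sec:weak}

An immersed curve can become singular in finite time, and a noncompact one may
have no smooth evolution at all.  The locality estimate shows that all
regularizations lead to the same continuation.

\begin{theorem}
  \label{thm:weak}
  To every proper curve $\vc$ in $\R^n$ belongs a unique family $J_t$,
  $t\ge0$, of locally integral one-currents in $\R^n$ without boundary, with
  the following properties.
  \begin{enumerate}
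  \item If $\vc^i$ are proper solutions on $[0,T]$ in some $\R^N\supset\R^n$
    whose initial curves converge to $\vc$, then $\vc^i(t)\to J_t$ for every
    $t\in[0,T]$.  Such sequences exist, with $N=n+1$, for every $T$.
  \item $J_0=\vc$, and $J_t$ is continuous in $t$.  There is an integral Brakke
    flow $\mu_t$, starting from the length measure of $\vc$, with
    $\mu_t\ge|J_t|$.
  \item If $\vc^i$ converges to $\vc$, then $J^i_t\to J_t$ for every $t$.  For
    any two proper curves,
    \[
    |J_t(\omega)-\tilde J_t(\omega)|\le\sup|d\omega|\;\sup_Rd_R(\vc,\tvc).
    \]
  \end{enumerate}
\end{theorem}

By (1), $J_t$ agrees with any proper solution that starts at $\vc$.  Also by
(1), it commutes with Euclidean motions, parabolic dilations, and reversal of
orientation.

\begin{proof}
  For each $i$ take an $i$-arc of $\vc$ and a smooth map $\vc^i$ that is close
  to it in $W^{1,1}$.  Lift $\vc^i$ to $(\eps p,\vc^i(p))$ with $\eps$ small.
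  Complete this arc to a ramp whose remaining part lies outside $\bar B_i$,
  which is possible if the period is large.  If the approximations are good
  enough, then these ramps converge to $\vc$, their length measures converge to
  that of $\vc$, and they satisfy $|x|\le1/i$ in $B_i$.  Let $\vX^i(t)$ be
  their evolutions.

  Apply Theorem~\ref{thm:locality} to $\vX^i$ and $\vX^j$.  Letting
  $i,j\to\infty$ and then $R\to\infty$ shows that $\int_{\vX^i(t)}\omega$ is a
  Cauchy sequence.  We call its limit $J_t(\omega)$.  The same argument,
  applied to $\vX^i$ and any other sequence in a common Euclidean space, proves
  (1), and hence uniqueness.

  By \eqref{eq:sphere} the function $\psi=(\rho^2-|\vX|^2-2t)_+^3$ is a
  subsolution of the heat equation on each $\vX^i$.  Therefore
  \begin{equation}
    \frac d{dt}\int\psi\,ds\le-\int\psi\,|\vX^i_{ss}|^2\,ds .
    \label{eq:length}
  \end{equation}
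  So the lengths, and the space-time integrals of the squared curvature, are
  locally bounded independently of $i$.  The closure theorem of Federer and
  Fleming shows that $J_t$ is locally integral.  Since
  $|\frac d{dt}\int\omega|\le\int|d\omega|\,|\vX^i_{ss}|\,ds$, the function
  $J_t(\omega)$ is locally H\"older continuous with exponent $\frac12$.  A
  subsequence of the $\vX^i$ converges to an integral Brakke flow
  \cite[\S7]{Ilmanen}, and $\mu_t\ge|J_t|$ by lower semicontinuity of mass.

  Any closed ball in $\R^{1+n}$ that misses $\R^n$ also misses $\vX^i(0)$ for
  large $i$.  By \eqref{eq:sphere}, if its radius is $\rho$, then the
  concentric ball of radius $\sqrt{\rho^2-2t}$ misses $\vX^i(t)$.  Using large
  balls we see that $J_t$ and $\mu_t$ are supported in $\R^n$.  This completes
  the proof of (2).

  The continuity in (3) follows from (1) by a diagonal argument.  For the
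  inequality, extend $\omega$ to $\R^{1+n}$ with a cutoff on the scale $r$, and
  apply Theorem~\ref{thm:locality} to ramps that approximate the two curves.
  Then let $i$, $R$ and $r$ tend to infinity, in this order.
\end{proof}

\section{Rotating expanding solitons}
\label{sec:expanders}

\subsection{Solitons and their spirals}
Fix an antisymmetric matrix $\cA$, and let $\cD_\lambda=\lambda^{1+2\cA}$.
This is a dilation by $\lambda$ combined with a rotation.  The curves
$\cD_{\sqrt t}\,\vC$, $t>0$, solve \eqref{eq:CS} exactly when
\begin{equation}
  \vC_{ss}=\bigl((\tfrac12+\cA)\vC\bigr)^\perp .
  \label{eq:soliton}
\end{equation}
After scaling, every rotating expanding soliton of \cite{AAAW} has this form.
We regard solitons as oriented curves.  For $\Gamma_\pm\in\Sph^{n-1}$ define a
Lipschitz curve, consisting of two generalized logarithmic spirals, by
\[
\Sigma(p)=\cD_p\Gamma_+\quad(p>0),\qquad
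\Sigma(p)=\cD_{-p}\Gamma_-\quad(p<0),\qquad\Sigma(0)=0 .
\]

We use the following result from \cite[\S\S6--7]{AAAW}.  Both ends of a
solution of \eqref{eq:soliton} go to infinity, and on each end there is a
vector $\Gamma\ne0$ with
\[
\vC=e^{\sigma(\frac12+\cA)}\Gamma+\cO(e^{-\sigma/2}),\qquad
d\sigma=\frac{|ds|}{|(\frac12+\cA)\vC|}.
\]
Take $|p|=|\Gamma|e^{\sigma/2}$ as parameter on each end.  We see that every
soliton has a Lipschitz parametrization that satisfies, for some pair
$(\Gamma_-,\Gamma_+)$,
\begin{equation}
  \vc(p)=\Sigma(p)+o(|p|)\qquad(|p|\to\infty).
  \label{eq:asymptotic}
\end{equation}
If $\vc$ is any Lipschitz curve with \eqref{eq:asymptotic}, then by
\eqref{eq:criterion} the rescaled curves
\[
\vc^\lambda(p)=\cD_\lambda^{-1}\vc(\lambda p)
\]
converge to $\Sigma$ as $\lambda\to\infty$.

\begin{theorem}
  \label{thm:classification}
  The two spirals of a soliton are distinct.  Every pair
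  $\Gamma_-\ne\Gamma_+$ belongs to exactly one solution of \eqref{eq:soliton}.
\end{theorem}
\begin{proof}
  Let $\Psi(\Gamma_-,\Gamma_+)$ be the weak solution with initial curve
  $\Sigma$, taken at time $1$.  By Theorem~\ref{thm:weak} and
  \eqref{eq:criterion}, $\Psi$ is continuous on $\Sph^{n-1}\times\Sph^{n-1}$.
  Since $\Sigma$ is invariant under $\cD_\lambda$, the weak solution at time
  $t$ is $\cD_{\sqrt t}\Psi$, and this tends to $\Sigma$ as $t\to0$.  Hence
  $\Psi$ is nonzero and injective off the diagonal.  On the diagonal $\Sigma$
  is its own reversal, so $\Psi=-\Psi=0$.

  Let $\vC$ be a soliton with spirals $(\Gamma_-,\Gamma_+)$.  The initial
  curves of the proper solutions $\cD_{\sqrt{t+1/i}}\,\vC$ converge to
  $\Sigma$.  Theorem~\ref{thm:weak} therefore gives
  \begin{equation}
    \Psi(\Gamma_-,\Gamma_+)=\vC\quad\text{as currents.}
    \label{eq:psi}
  \end{equation}
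  Solitons are analytic.  By Lemma~\ref{lem:analytic} and \eqref{eq:psi} the
  spirals are distinct, and they determine the soliton.

  At a critical point of $\frac12|\vC|^2$ its second derivative is
  $1+\frac12|\vC|^2>0$.  So there is exactly one such point, and the solitons
  are parametrized by
  \[
  T\Sph^{n-1}=\{(\vC,\vT):|\vT|=1,\ \langle\vC,\vT\rangle=0\}.
  \]
  The distance to the origin increases along both halves of the soliton.  It
  follows that its current depends continuously on $(\vC,\vT)$, and that this
  current tends to zero as $|\vC|\to\infty$.

  Let $\Phi$ send $(\vC,\vT)$ to the pair of spirals.  We know that $\Phi$ is
  injective, with values in the complement of the diagonal.  If $z_i\to z$ in
  $T\Sph^{n-1}$, then by \eqref{eq:psi} every limit point $g$ of $\Phi(z_i)$
  satisfies $\Psi(g)=\Psi(\Phi(z))\ne0$.  Thus $g=\Phi(z)$, and $\Phi$ is
  continuous.  If $\Phi(z_i)$ converges to a point $g$ off the diagonal, then
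  the currents converge to $\Psi(g)\ne0$, so the $z_i$ are bounded.  Thus
  $\Phi$ has closed image.  Its domain and target both have dimension $2n-2$,
  so the image is open by invariance of domain.  The target is connected, and
  hence $\Phi$ is onto.
\end{proof}

\subsection{Convergence to the soliton}
The next theorem places no restriction on the initial curve in bounded
regions, and the solution may pass through singularities.

\begin{theorem}
  \label{thm:attraction}
  Let $\vc$ be a Lipschitz curve that satisfies \eqref{eq:asymptotic} with
  $\Gamma_-\ne\Gamma_+$.  Let $J_t$ be its weak solution, and let $\vC$ be the
  soliton with these spirals.  Then
  \[
  \cD_{\sqrt t}^{-1}J_t\to\vC\qquad(t\to\infty).
  \]
  If in addition $\vc_p-\Sigma_p\to0$ as $|p|\to\infty$, then the convergence
  is locally smooth away from the self-intersections of $\vC$.
\end{theorem}
\begin{proof}
  The weak solution of $\vc^\lambda$ at time $1$ is
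  $\cD_\lambda^{-1}J_{\lambda^2}$.  The first claim thus follows from
  Theorem~\ref{thm:weak}(3) and \eqref{eq:psi}.

  Under the additional hypothesis $\vc^\lambda\to\Sigma$ in
  $W^{1,1}_{\rm loc}$, so the length measures converge as well.  Consider any
  sequence of evolving ramps whose initial curves converge to $\Sigma$, and
  whose initial length measures converge to $|\Sigma|$.  Let $\mu_t$ be a
  subsequential limit in the sense of Brakke flows.  Let $\nu_t$ be the length
  measure of $\cD_{\sqrt t}\,\vC$.  By Theorem~\ref{thm:weak}(1) and
  Lemma~\ref{lem:analytic} we have $\mu_t\ge\nu_t$.

  With $\psi$ as in \eqref{eq:length}, Brakke's inequality says that
  \[
  \mu_{t_2}(\psi)-\mu_{t_1}(\psi)\le\int_{t_1}^{t_2}\!\!\int
  \bigl(\psi_t-\operatorname{div}_{\rm tan}D\psi-\psi|\mathbf k|^2\bigr)
  \,d\mu_t\,dt ,
  \]
  where $\mathbf k$ is the generalized curvature.  The integrand is
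  nonpositive.  For $\nu_t$ the same formula holds with equality.  The tangent
  lines and curvatures of the two flows agree $\nu_t$-almost everywhere, by
  locality of the curvature of integral one-varifolds \cite{LeonardiMasnou}.
  Subtracting, we find that $(\mu_t-\nu_t)(\psi)$ is nonincreasing for $t>0$.
  It tends to zero as $t\to0$, because
  \[
  \limsup_{t\to0}\mu_t(\psi)\le|\Sigma|(\psi)\le\liminf_{t\to0}\nu_t(\psi).
  \]
  Hence $\mu_t=\nu_t$ for all $t>0$.

  Smooth flows that converge as Brakke flows to a smooth flow of multiplicity
  one converge smoothly, by White's regularity theorem \cite{White}.  So at
  time $1$ the ramps converge smoothly to $\vC$ away from its
  self-intersections.

  This holds for every such sequence of ramps.  Fix a compact set that avoids
  the self-intersections, and an integer $k$.  Then for large $\lambda$ all
  sufficiently good ramp approximations of $\vc^\lambda$ are, at time $1$ and
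  on this set, $C^k$ close to $\vC$.  Otherwise a diagonal sequence would
  contradict what we have just shown.  The same is therefore true of their
  limit $\cD_\lambda^{-1}J_{\lambda^2}$.
\end{proof}

For $\cA=0$ the spirals are rays and the soliton is a Brakke wedge, or a line.
In this case Theorem~\ref{thm:attraction} says that a space curve whose ends
have different limiting directions becomes asymptotically planar.  For
$\cA\ne0$ it shows that each of the rotating expanders of \cite{AAAW}, planar
or not, describes the long time behaviour of all curves that share its ends.

\end{document}
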